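\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath}
\usepackage[a4paper, hmargin=2cm, vmargin={3cm, 3cm}]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\bb}{\bar\beta}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbf A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
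\newcommand{\cZ}{\mathcal Z}
\newcommand{\sd}{\mathsf d}
\newcommand{\sD}{\mathsf D}
\newcommand{\sa}{\mathsf a}
\newcommand{\sI}{\mathsf I}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\supp}{supp}

\title{Correlation decay for U(1) lattice Higgs theory:\\ all gauge couplings and the order of the mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the U(1) lattice Yang--Mills--Higgs model with inverse gauge coupling $\beta$ and Higgs length $\alpha$ in dimension $d\ge2$. We prove that there is a constant $\alpha_0(d)$ such that all local observables have exponentially decaying correlations for every $\alpha\ge\alpha_0(d)$ and every $\beta\ge0$. When $\beta/\alpha$ is large, we show that the mass is bounded above and below by constant multiples of $\sqrt{\alpha/\beta}$. This improves a theorem of Chatterjee and Yakir, in which $\alpha$ grows linearly with $\beta$. The proof uses two replicas of the model. We condition on their defects up to exchange, and show that convexity of the action is restored one scale at a time.
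\end{abstract}

\section{Introduction}
This paper is about the range of parameters in which the Higgs mechanism produces a mass in abelian lattice gauge theory. Let $d\ge2$ and $\La=\La_n=\{-n,\dots,n\}^d$, and write $E$ and $P$ for the positively oriented edges and plaquettes of $\La$. In the unitary gauge, the U(1) Yang--Mills--Higgs measure with free boundary condition is the probability measure on $[-\pi,\pi]^E$ given by
\begin{equation}\label{eq:measure}
{\rm d}\mu_\La(\theta)=\frac1{\cZ}\exp\Big(\beta\sum_{p\in P}\cos(\sd\theta_p)+\alpha\sum_{e\in E}\cos\theta_e\Big)\prod_{e\in E}{\rm d}\theta_e\,.
\end{equation}
Here $\sd$ is the lattice exterior derivative, so that $\sd\theta_p$ is the oriented sum of $\theta$ around $p$.

\subsection{Main results}
Throughout we set
\[
\bb=\max\{\alpha,\beta\},\qquad \la=\sqrt{\bb/\alpha}\,.
\]
If the cosines in~\eqref{eq:measure} are replaced by parabolas, one gets the Gaussian Proca field, whose correlation length is of order $\la$ when $\beta\ge\alpha$.

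\begin{theorem}\label{thm:main}
For every $d\ge2$ there are $\alpha_0,C,c>0$, depending only on $d$, with the following property. Let $\alpha\ge\alpha_0$, $\beta\ge0$ and $n\ge1$. If $f$ and $g$ are bounded measurable functions of the edge variables in $S_f\subset E$ and $S_g\subset E$ respectively, then
\[
\big|\Cov_{\mu_\La}(f,g)\big|\le \bb^{\,C}\,|S_f|\,\|f\|_\infty\|g\|_\infty\, e^{-c\dist(S_f,S_g)/\la}\,.
\]
\end{theorem}

The rate is optimal. By Ginibre's inequality~\cite{Ginibre} the Fourier coefficients of $\mu_\La$ increase with $\La$, so $\mu_{\La_n}$ converges to a translation invariant measure $\mu$. Define the \emph{mass} $\mathfrak m(\alpha,\beta)$ as the supremum of all $t\ge0$ such that $\Cov_\mu(f,g_z)=O(e^{-t|z|_\infty})$ for all bounded local $f,g$, where $g_z$ is the translate of $g$ by $z$.

\begin{theorem}\label{thm:mass}
For every $d\ge 2$ there are $\alpha_0,C,c>0$ such that, for all $\alpha\ge\alpha_0$ and $\beta\ge C\alpha$,
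\[
c\sqrt{\alpha/\beta}\le\mathfrak m(\alpha,\beta)\le C\sqrt{\alpha/\beta}\,.
\]
\end{theorem}

\subsection{Related works}
The phase diagram of~\eqref{eq:measure} was described by Fradkin and Shenker~\cite{FrSh}. The expansions of Osterwalder and Seiler~\cite{OS,Seiler} give a mass gap when $\beta$ is small, and when $\alpha$ and $\alpha/\beta$ are large. The work closest to ours is that of Chatterjee and Yakir~\cite{CY}. They prove that $\Cov(\theta_e,\theta_{e'})$ decays exponentially when the ratio $\alpha/\beta$ is fixed and $\beta$ is large in terms of it, and they indicate how to reach $\alpha\ge\beta/\log\beta$. We know of no weaker condition in the literature on the Higgs regime of~\eqref{eq:measure}. They leave open the growth of
\[
\psi(\beta)=\inf\{\alpha\ge0:\text{the model with parameters $(\alpha,\beta)$ has a mass gap}\}.
\]
Theorem~\ref{thm:main} contains their theorem and shows that $\psi$ is bounded.

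The proof in~\cite{CY} follows Balaban, Imbrie, Jaffe and Brydges~\cite{BIJB}, who treated a weakly coupled model with a Higgs field of variable length; see also~\cite{Goswami}. Kennedy and King~\cite{KK} proved long-range order in the non-compact abelian model. Proca scaling limits were obtained in~\cite{Chatterjee,RYZ}.

\begin{remark}
We do not find the best $\alpha_0$, and we prove nothing for $\alpha<\alpha_0$. Some restriction on $\alpha$ is needed, since the pure gauge theory in $d=4$ is massless for large $\beta$~\cite{Guth,FS82}. For $d\ge4$, small $\alpha>0$ and large $\beta$, the Marcu--Fredenhagen order parameter is known to detect a separate phase~\cite{Barata,Forsstrom}.
\end{remark}

\subsection{Rough idea of the proof}
An expansion around the Proca field needs most boxes of side $\la$ to be free of large field values. When $\alpha$ is fixed and $\beta\to\infty$ this fails: large values and vortices have a small but fixed density. On scales below $\la$ they interact like dipoles, and such an interaction is not absolutely summable. We therefore work with convexity, which is an $\ell^2$ notion.

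We first reveal a noisy observation of the field wherever that observation is large. Given these \emph{defects}, the action is uniformly convex. Next we take two independent replicas, group their defects into a hierarchy of well separated clusters, and forget which replica carries which defects on each cluster. This leaves one sign per cluster. The conditional measure is symmetric in the replicas, so it suffices to bound conditional covariances.

Summing over a sign destroys convexity near its cluster. The key estimate, Proposition~\ref{prop:convex}, says that convexity returns, with a summable loss, once the field is integrated over a large neighborhood of the cluster. We do this up to scale $\la$. The clusters that remain are rarer than any power of $1/\bb$, and disagreement percolation finishes the proof. In $d=2$ we must also show that vortices form neutral groups.

Several ingredients are adapted from elsewhere. Exchanging replicas on clusters is in the spirit of~\cite{Sheffield}, and disagreement percolation is due to van den Berg and Maes~\cite{vdBM}. Convexity is gained from an auxiliary Gaussian variable in~\cite{BB}, and from one step of integration in~\cite{CDM}. Hierarchies of sparse sets appear in~\cite{FS81,Gacs,DRS}. Neutralizing planar charges scale by scale is the idea of Fr\"ohlich and Spencer~\cite{FS81}, and mixtures of Villain models are used for the XY model in~\cite{AHPS}. We couple Langevin dynamics as in~\cite{FuSp}, and our weighted estimates follow the methods of Combes and Thomas~\cite{CT} and Meyers~\cite{Meyers}.

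\subsection{Notation and lattice terminology}
The elements of $\cC=E\cup P$ are called \emph{cells}. Distances are $\ell^\infty$ distances between centers. The set $B(x,r)$ of cells within distance $r\ge1$ of $x$ has at most $(5r)^d$ elements. The \emph{$r$-components} of a set of cells are its components when cells at distance at most $r$ are joined. For a function $u$ on edges we write $u_p=\sd u_p$, so that $u_x$ is defined for every cell $x$. The adjoint of $\sd$ on $\La$ is $\sd^*$. We put
\[
J_e=\bar J_e=\alpha,\qquad J_p=\beta,\qquad \bar J_p=\bb,\qquad (\sD u)_x=\bar J_x^{1/2}\,u_x\,.
\]
For $v\in\bZ^P$ let $\Fill(v)$ be the least value of $\|m\|_1$ over $m\in\bZ^E$ with $\sd m=v$, or $\infty$ if there is no such $m$. We call $m$ a \emph{filling} of $v$. Unmarked norms are $\ell^2$ or operator norms.

The constants $C,c>0$ depend only on $d$ and may vary between occurrences. We always assume that $\alpha$ is large in terms of $d$, and in terms of $K$ in statements that involve an exponent $K$. We also assume $n\ge\la$, since otherwise Theorem~\ref{thm:main} is trivial.

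\section{Setting up the replica representation}

\subsection{Labels}
Let $\theta\sim\mu_\La$, and let $(\xi_x)_{x\in\cC}$ be independent centered Gaussians with variances $1/(2\bar J_x)$, independent of $\theta$. For an edge $e$, let $s_e\in(-\pi,\pi]$ be $\theta_e+\xi_e$ reduced modulo $2\pi$, and let $A_e=s_e-\xi_e$. Thus $A\in\bR^E$ is a lift of $\theta$. For a plaquette $p$, let $s_p=A_p+\xi_p$. The density of $(A,s)$ is proportional to
\[
\prod_{x\in\cC}\exp\big(J_x\cos A_x-\bar J_x(A_x-s_x)^2\big)\prod_{e\in E}\one_{\{|s_e|\le\pi\}}\,.
\]

\begin{definition}
For $j\in\bZ$ let $\sI_j=[2\pi j-\frac12,2\pi j+\frac12]$. The \emph{label} $\omega_x$ is the interval $\sI_j$ containing $s_x$, or the point $s_x$ if there is no such interval. A cell is a \emph{defect} if $\omega_x\ne\sI_0$. A plaquette is \emph{singular} if its label is a point. We set $q_x=j$ if $\omega_x=\sI_j$ and $q_x=0$ otherwise, and regard $q$ as an element of $\bZ^P$.
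\end{definition}

The density of $(A,\omega)$ is proportional to $\exp(-\sum_xU_x^{\omega_x}(A_x))$, where
\[
U_x^{\omega}(t)=-J_x\cos t-\log\int_\omega e^{-\bar J_x(t-s)^2}\,{\rm d}s
\]
and integration over a point means evaluation.

\begin{claim}\label{claim:U}
For every label $\omega$ we have $J_x/2\le(U_x^\omega)''\le3\bar J_x$. Moreover, for $j\in\bZ$,
\begin{equation}\label{eq:shift}
U_p^{\sI_j}(t+2\pi j)=U_p^{\sI_0}(t),\qquad \big|(U_e^\omega)'(t+2\pi j)-(U_e^{\sI_0})'(t)\big|\le C\alpha(1+|j|).
\end{equation}
\end{claim}
\begin{proof}
Give $s\in\omega$ the density proportional to $e^{-\bar J(t-s)^2}$. Then
\[
U'=J\sin t+2\bar J(t-\bE s),\qquad U''=J\cos t+2\bar J-4\bar J^2\Var s\,.
\]
Since edge labels lie in $[-\pi,\pi]$, everything is immediate except the lower bound on $U''$ for $\omega=\sI_j$. A Gaussian conditioned on an interval has smaller variance~\cite{BL}, so $U''\ge J\cos t\ge J/2$ when $|t-2\pi j|\le1$. For other $t$, the log-density of $s$ decreases at rate at least $\bar J$ from one endpoint of $\sI_j$. Comparison with an exponential variable gives $\Var s\le2/\bar J^2$, and so $U''\ge\bar J-8$.
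\end{proof}

\subsection{Rare sets}
\begin{definition}
A random set $X$ of cells is \emph{$(r,\eps)$-rare} if $\bP(S\subset X)\le\eps^{|S|}$ for every set $S$ of cells with pairwise distances greater than $r$. It is \emph{$t$-sparse} if it is $(C,e^{-ct})$-rare.
\end{definition}

\begin{claim}\label{claim:rules}
{\rm(a)} If $X_i$ is $(r,\eps_i)$-rare and the numbers $t_i>0$ sum to $1$, then $\bigcup X_i$ is $(r,\sum\eps_i^{t_i})$-rare.

{\rm(b)} Let $X$ be $(r,\eps)$-rare and $r'\ge1$. The set of $x$ for which $B(x,r')$ contains $j$ cells of $X$ with pairwise distances greater than $r$ is $\big(2r'+r,((5r')^d\eps)^j\big)$-rare.
\end{claim}
\begin{proof}
For (a), sum over the partitions $(S_i)$ of $S$, using $\min_i\eps_i^{|S_i|}\le\prod_i\eps_i^{t_i|S_i|}$. For (b), sum over the choices of $j$ cells near each point of $S$.
\end{proof}

In particular, for large $t$, sparseness is preserved by bounded unions and by passing to bounded neighborhoods. Let $\cS$ be the set of plaquettes with $\dist(\theta_p,2\pi\bZ)>\frac14$ or $|\xi_p|>\frac14$. Then
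\begin{equation}\label{eq:offS}
p\notin\cS\quad\Longrightarrow\quad p\text{ is not singular and }|A_p-2\pi q_p|\le\tfrac14\,.
\end{equation}

\begin{lemma}\label{lem:sparse}
The set of defects and the set $\{e:|A_e|>1\}$ are $\alpha$-sparse, and $\cS$ is $\bb$-sparse. For $r\ge\alpha$, the set $\{p:|q_p|>r\}$ is $r$-sparse.
\end{lemma}
\begin{proof}
The function $e^{J\cos t}$ has non-negative Fourier coefficients, and its mean satisfies $z(J)\ge ce^J/\sqrt{1+J}$. Let $\cZ'$ be the partition function with the cells of $S$ omitted. Keeping only the zero modes on $S$ gives $\cZ\ge \cZ'\prod_{x\in S}z(J_x)$, and hence
\[
\bE\exp\Big(\sum_{x\in S}J_x(1-\cos\theta_x)\Big)\le\prod_{x\in S}C\sqrt{1+J_x}\,.
\]
By Markov's inequality $\{e:|\theta_e|>\frac1{20}\}$ is $\alpha$-sparse and $\{p:\dist(\theta_p,2\pi\bZ)>\frac14\}$ is $\bb$-sparse. (If $\beta<\alpha$, use that each plaquette of the second set has an edge in the first.) Also $\bP(|\xi_x|>t)\le e^{-\bar J_xt^2}$, independently over $x$. A cell near which all $|\theta_e|$ and $|\xi_x|$ are at most $\frac1{20}$ is not a defect, and $A_e=\theta_e$ there. Finally, $|q_p|>r$ forces $|\xi_x|\ge r$ at $p$ or at one of its edges.
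\end{proof}

\subsection{Two replicas and their clusters}
Let $(\theta',A',\omega',q')$ be an independent copy of $(\theta,A,\omega,q)$, and write $\bA=(A,A')$. Let $\gamma=\gamma(d)\in(0,\frac12]$ be the constant of Lemma~\ref{lem:weight} below, and put
\[
b=(2d+2)(d+1)+1,\qquad a=\Big\lceil\frac{b(d+3)+2}{\gamma}\Big\rceil,\qquad \ell_0=\alpha,\quad\ell_{k+1}=\ell_k^a,\quad N_k=\ell_k^b\,.
\]
Let $k_*$ be the largest $k\ge1$ with $\ell_k^2\le\la$, or $0$ if there is none. In both cases
\begin{equation}\label{eq:top}
\bb=\alpha\la^2\le\ell_{k_*}^{4a+1}.
\end{equation}

\begin{definition}
Let $\cB_0$ be the set of cells that are defects in at least one replica. For $k<k_*$, an $\ell_{k+1}$-component $Z$ of $\cB_k$ is a \emph{tame cluster of level $k$} if it has no singular plaquette in either replica and
\[
|Z|\le N_k,\qquad\Fill(q\one_Z)\le N_k,\qquad\Fill(q'\one_Z)\le N_k\,.
\]
Removing these clusters from $\cB_k$ gives $\cB_{k+1}$. The cells of $\cB_{k_*}$ are \emph{wild}, and its $\la$-components are the \emph{wild clusters}.
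\end{definition}

The first of our two main estimates is proved in Sections~\ref{sec:wild} and~\ref{sec:plane}.

\begin{proposition}\label{prop:wild}
For every $K$, the set of wild cells is $(C\la,\bb^{-K})$-rare.
\end{proposition}

Every component examined in the definition lies in a single cluster, and the conditions are symmetric in the replicas. Hence exchanging $\omega$ and $\omega'$ on one cluster changes neither the clusters nor their levels. Condition on the clusters and on the unordered pairs $\{\omega|_Z,\omega'|_Z\}$. The labels are then determined by one sign $\sigma_Z$ per cluster, which we take to be a fair coin if $\omega|_Z=\omega'|_Z$. All sign patterns are allowed, and the conditional density of $(\sigma,\bA)$ is proportional to
\begin{equation}\label{eq:quenched}
\exp\Big(-\sum_{x\in\cC}U_x\Big),\qquad U_x=U_x^{\omega_x}(A_x)+U_x^{\omega_x'}(A_x')\,.
\end{equation}

\subsection{The effective action of a cluster}
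We attach a set of edges $R_Z$, called a \emph{region}, to each tame cluster $Z$, by induction on its level $k$. Take the edges within distance $\ell_{k+1}/10$ of $Z$. Among the regions of lower level, add each maximal one that comes within distance $2$ of these edges. For a region $R$, let $\cC(R)$ consist of its edges and all plaquettes containing one of them. Let $\partial R$ be the set of edges of these plaquettes that are not in $R$.

Since $Z$ is farther than $\ell_{k+1}$ from $\cB_k\setminus Z$, induction gives the following facts.
\begin{itemize}
\item $R_Z$ lies within distance $\ell_{k+1}/5$ of $Z$, so $\cC(R_Z)$ has diameter at most $\ell_{k+1}^2\le\la$.
\item Two regions are either nested or at distance greater than $2$.
\item A cell of $\cB_0\cap\cC(R_Z)$ lies in $Z$, or in a cluster of lower level whose region is inside $R_Z$.
\end{itemize}
For $R=R_Z$, define a function of the field on $\partial R$ by
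\[
e^{-V_R}=\sum_{\sigma}\int\exp\Big(-\sum_{x\in\cC(R)}U_x\Big)\prod_{e\in R}{\rm d}\bA_e\,,
\]
where the sum is over the signs of all clusters in $\cC(R)$. For $u:R\cup\partial R\to\bR^2$ put $\cE_R(u)=\sum_{x\in\cC(R)}|(\sD u)_x|^2$. We write $\hat u$ for the minimizer of $\cE_R$ among fields equal to $u$ on $\partial R$, and $\partial_u$ for the derivative in direction $u$. Let $\kappa_0=\frac12$ and $\kappa_{k+1}=\kappa_k-1/\ell_k$, so that $\kappa_k\ge\frac14$ for all $k$. The second main estimate is proved in Section~\ref{sec:convex}.

\begin{proposition}\label{prop:convex}
Let $R$ be a region of level $k$. At every value of the boundary field, and for every $h:\partial R\to\bR^2$,
\[
\kappa_{k+1}\,\cE_R(\hat h)\le\partial_h^2V_R\le3\,\cE_R(\hat h)\,.
\]
\end{proposition}

We use it through the \emph{surrogate action}
\[
\widetilde V_R(\bA)=V_R(\bA|_{\partial R})+\tfrac12\cE_R(\bA-\hat\bA)\,.
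\]
The integral of $e^{-\widetilde V_R}$ over the field in $R$ is a constant multiple of $e^{-V_R}$. So we may discard the signs in $\cC(R)$ and replace $\sum_{\cC(R)}U_x$ by $\widetilde V_R$ without changing the law of anything outside $R$. Since $\cE_R(u)=\cE_R(\hat u)+\cE_R(u-\hat u)$, the proposition gives
\begin{equation}\label{eq:surrogate}
\partial_u^2\widetilde V_R=\langle\sD u,\sa\,\sD u\rangle,\qquad\kappa_{k+1}\le\sa\le3\,.
\end{equation}
Here $\sa=\sa(\bA)$ is a symmetric operator on $\ell^2(\cC(R);\bR^2)$, taken to be the identity on the orthogonal complement of the range of $\sD$.

\section{Decay of correlations}
In this section we prove Theorem~\ref{thm:main}, assuming Propositions~\ref{prop:wild} and~\ref{prop:convex}.

\subsection{The conditional measure}
An edge is \emph{exterior} if it lies in no region. It is \emph{large} if it is exterior and $\max\{|A_e|,|A_e'|\}>\bb$. Let $\cQ$ be the $\sigma$-algebra generated by the clusters, the unordered pairs of labels on them, and the set of large edges. Given $\cQ$, the law of $(\sigma,\bA)$ is~\eqref{eq:quenched} with one constraint on each exterior edge. We view it as a system with three kinds of \emph{spins}:
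\begin{itemize}
\item the field on an exterior edge;
\item all fields and signs in a maximal region, located together at one of its edges;
\item at each wild cell, a copy of the sign of its cluster, where copies within distance $\la$ must agree.
\end{itemize}
The density is a product of factors of range at most $2\la$, and regions interact only with exterior edges.

Partition space into cubic \emph{blocks} of side $L=\lceil K_0\la\log\bb\rceil$, where $K_0=K_0(d)$ is chosen in the next proof. Note that $L\le\bb$. The distance between two blocks is the $\ell^\infty$ distance between their indices in $\bZ^d$. A block is \emph{good} if no wild cell or large edge lies within distance $L$ of it.

\subsection{A condition ensuring mixing}
\begin{lemma}\label{lem:block}
Condition on $\cQ$. Let $Q$ be a good block and $\Sigma$ a set of other blocks. Consider two configurations on $\Sigma$ that agree on the blocks at distance $1$ from $Q$. The two conditional laws of the spins in $Q$ are within $1/\bb$ in total variation.
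\end{lemma}
\begin{proof}
Among the spins not located in $\Sigma$, let $W$ consist of the exterior edges within distance $L/2$ of $Q$ and the maximal regions that come within distance $L/2+2$ of $Q$. Any other spin that interacts with $W$ is either in $\Sigma$, with the same value in both configurations, or is an exterior edge outside $\Sigma$ at distance between $L/2$ and $L$ from $Q$. Let $\tau$ be the field on the latter edges. Its entries lie in $[-\bb,\bb]$. It suffices to compare the laws on $W$ for two values $\tau,\tau'$.

Let $\zeta$ be the field on the exterior edges of $W$ within distance $2\la$ of $Q$. Given $\zeta$, the law of the spins in $Q$ does not depend on $\tau$. So we only need to compare the laws of $\zeta$. Replace the regions in $W$ by their surrogates, and let $\eta$ be the remaining fields in $W$. The density of $\zeta$ is proportional to
\[
\cZ(\zeta,\tau)=\int e^{-H(\zeta,\eta,\tau)}\,{\rm d}\eta\,,
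\]
where $H$ collects the terms that involve $W$, and all exterior variables are confined to $[-\bb,\bb]$. By Claim~\ref{claim:U} and~\eqref{eq:surrogate}, the Hessian of $H$ is $\sD^*\sa\sD$, where $0\le\sa\le3$ is a direct sum over sets of diameter at most $\la$. For $u$ supported in $W$ we have $\langle\sD u,\sa\sD u\rangle\ge c\|\sD u\|^2$. (If $\beta<\alpha$ there are no regions, and the edge terms alone give this bound.)

Let $w=\exp(-\eps\dist(\cdot,Q)/\la)$. Since $\sqrt{\bb}/\la=\sqrt\alpha$, we have
\[
\|(w^{\pm1}\sD w^{\mp1}-\sD)u\|\le C\eps\sqrt\alpha\,\|u\|\le C\eps\|\sD u\|,\qquad\|w\sa w^{-1}-\sa\|\le C\eps\,.
\]
Hence, for a small enough $\eps=\eps(d)$,
\begin{equation}\label{eq:CT}
\langle\sD w^2u,\sa\sD u\rangle\ge c\|\sD wu\|^2\ge\|wu\|^2.
\end{equation}

Replace the constraints on $\eta$ by convex penalties $j(|\cdot|-\bb)_+^2$. Fix $\zeta$, and run the Langevin dynamics for $\eta$ under $\tau$ and under $\tau'$, with the same initial state and noise. On the coordinates of $\eta$, the difference $u$ solves
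\[
\dot u=-\sD^*\sa_t\sD(u+\tau-\tau')-\mathsf p_tu,\qquad u_0=0,
\]
where $\sa_t$ is an average of values of $\sa$ and $\mathsf p_t\ge0$ is diagonal. Pairing with $w^2u$ and using~\eqref{eq:CT} gives
\[
\sup_t\|wu_t\|\le\sup_t\|w\sD^*\sa_t\sD(\tau-\tau')\|\le C\bb^2L^de^{-\eps L/4\la}.
\]
The gradient $\nabla_\zeta H$ is $C\bb$-Lipschitz and involves only edges within distance $4\la$ of $Q$, where $w\ge c$. By uniform convexity, both dynamics converge to equilibrium in Wasserstein distance. Letting $t\to\infty$ and then $j\to\infty$, we obtain
\[
\big\|\nabla_\zeta\log\cZ(\zeta,\tau)-\nabla_\zeta\log\cZ(\zeta,\tau')\big\|\le C\bb^3L^de^{-\eps L/4\la}.
\]
The variable $\zeta$ ranges over a cube of diameter at most $C\bb L^d$. So the logarithm of the ratio of the two densities oscillates by at most $C\bb^{2d+4-\eps K_0/4}$. We take $K_0=4(2d+6)/\eps$.
\end{proof}

\subsection{Proof of the main result}
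\begin{lemma}\label{lem:decay}
Let $S_1,S_2$ be deterministic sets of edges. For $i=1,2$, let $F_i$ be a bounded random variable which, given $\cQ$, is a function of the spins within distance $\la$ of $S_i$. Then
\[
\bE\big|\Cov(F_1,F_2\mid\cQ)\big|\le\bb^{\,C}|S_1|\,\|F_1\|_\infty\|F_2\|_\infty\,e^{-c\dist(S_1,S_2)/\la}.
\]
\end{lemma}
\begin{proof}
Condition on $\cQ$, and let $\Sigma_i$ be the set of blocks within distance $\la$ of $S_i$. We build two samples of the spin system. Draw them independently on $\Sigma_1$, and call these blocks \emph{infected}. As long as some undrawn block is at distance exactly $2$ from the infected set, draw it in both samples from an optimal coupling of its conditional laws. Infect it if the samples differ there. By Lemma~\ref{lem:block}, a good block is infected with conditional probability at most $1/\bb$.

When the procedure stops, the samples agree on all blocks at distance $2$ from the infected set. By the Markov property we may complete them so that they agree at all larger distances. The second sample is independent of the first sample's values on $\Sigma_1$. Hence $|\Cov(F_1,F_2\mid\cQ)|$ is at most $2\|F_1\|_\infty\|F_2\|_\infty$ times the probability that the infection comes within distance $1$ of $\Sigma_2$.

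Let $t=\lfloor\dist(S_1,S_2)/2L\rfloor-3$. We may assume $t\ge1$. On the event above there are distinct infected blocks $Q_0\in\Sigma_1$ and $Q_1,\dots,Q_t\notin\Sigma_1$, with consecutive ones at distance $2$. There are at most $C|S_1|5^{dt}$ such sequences.

The large edges form a $\bb$-sparse set, since $|A_e|\le\pi+|\xi_e|$. Any $j$ blocks include at least $5^{-d}j$ with pairwise distances at least $5$. By Proposition~\ref{prop:wild} and Claim~\ref{claim:rules}(a), the probability that none of $j$ given blocks is good is therefore at most $(CL^d\bb^{-K/2})^{5^{-d}j}\le\bb^{-j}$, for a suitable $K=K(d)$. Averaging over $\cQ$, a given sequence is infected with probability at most $(2/\bb)^t$. The total is at most $C|S_1|\bb^{-t/2}$, and the lemma follows from the choice of $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F_1=f(\theta)-f(\theta')$ and $F_2=g(\theta)-g(\theta')$. Exchanging the two replicas preserves their law and every event in $\cQ$, and changes the sign of $F_1$. Thus $\bE[F_1\mid\cQ]=0$, and
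\[
2\Cov_{\mu_\La}(f,g)=\bE[F_1F_2]=\bE\Cov(F_1,F_2\mid\cQ)\,.
\]
Now apply Lemma~\ref{lem:decay}.
\end{proof}

\section{Convexity of the effective action}\label{sec:convex}
In this section we prove Proposition~\ref{prop:convex}. Regions exist only when $k_*\ge1$, so here $\beta=\bb$ and $J_x=\bar J_x$.

\subsection{Some elliptic preliminaries}
We need a power-law decay estimate that is uniform in $\la$. Call $u$ \emph{harmonic} on a set of edges if $\alpha u+\beta\sd^*\sd u=0$ there. Equivalently, $\sD u\perp\sD u'$ for all $u'$ supported in that set.

\begin{claim}\label{claim:interior}
If $u$ is harmonic on the edges of $B(y,r)$ and $1\le r'\le r\le n$, then
\[
\|\sD u\|_{B(y,r')}\le C\,(r'/r)\,\|\sD u\|_{B(y,r)}\,.
\]
\end{claim}
\begin{proof}
We may assume $r\ge20r'$. Applying $\sd^*$ to the equation gives $\sd^*u=0$. So both $u$ and $\sd u$ are annihilated on $B(y,r-2)$ by $\la^{-2}+\Delta$, where $\Delta=\sd\sd^*+\sd^*\sd$. The cells of $\La$ parallel to a given cell form a rectangular grid. On each grid $\Delta$ acts as the non-negative graph Laplacian plus a non-negative diagonal term. Hence $|\sD u|$ is subharmonic on each grid within $B(y,r-2)$, and it stays subharmonic under even reflection in the sides of the grid.

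A non-negative subharmonic function on a cube in $\bZ^d$ is bounded at the center by $C$ times its average. This follows from the standard bound $Ct^{1-d}$ on the exit distribution of a ball of radius $t$~\cite[Chapter~6]{LL}. Thus $|(\sD u)_x|^2\le Cr^{-d}\|\sD u\|^2_{B(y,r)}$ for $x\in B(y,r')$. Sum over $x$ and use $d\ge2$.
\end{proof}

Let $s\ge1$ and $j_0\ge1$ satisfy $2^{j_0}s\le n$, and let the region $R$ contain all edges of $B(y,2^{j_0}s)$. Split $\cC(R)$ into shells. Shell $0$ is $B(y,s)$, shell $i$ is $B(y,2^is)\setminus B(y,2^{i-1}s)$ for $0<i<j_0$, and shell $j_0$ is the rest. Let $w_y=2^{\gamma(i-j_0)}$ on shell $i$. Let $\Pi$ be the orthogonal projection of $\ell^2(\cC(R);\bR^2)$ onto $\{\sD u:\supp u\subset R\}$.

\begin{lemma}\label{lem:weight}
There is $\gamma=\gamma(d)\in(0,\frac12]$ such that the following holds. Let $\sa$ be symmetric with $\frac14\le\sa\le3$, and with no entries between cells at distance greater than $s$. Then, with $w=w_y$,
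\[
\|w\Pi(2-\sa)w^{-1}\|\le\tfrac{15}8,\qquad\|w\Pi w^{-1}\|\le2,\qquad\|w\sa w^{-1}\|\le4\,.
\]
Moreover $\|w^{-1}\sD\hat h\|\le C\|\sD\hat h\|$ for every $h:\partial R\to\bR^2$.
\end{lemma}
\begin{proof}
Let $\chi_i$ be the indicator of shell $i$. For $0\le j<j_0$ define $\Pi_j$ like $\Pi$, with the edges of $B(y,2^js)$ in place of $R$. Put $\Pi_{-1}=0$ and $\Pi_{j_0}=\Pi$. Then $\Pi$ is the sum of the orthogonal projections $\Pi_j-\Pi_{j-1}$. The range of the $j$th one vanishes on the shells $i>j+1$. For $j\ge1$ it consists of vectors $\sD u$ with $u$ harmonic on $B(y,2^{j-1}s)$. By Claim~\ref{claim:interior},
\[
\|\chi_i(\Pi_j-\Pi_{j-1})\|\le C2^{i-j}\one_{\{i\le j+1\}},\qquad\text{and so}\qquad\|\chi_i\Pi\chi_{i'}\|\le C2^{-|i-i'|}.
\]
The last bound also holds for $\sa$, which only connects equal or adjacent shells. Conjugation by $w$ therefore changes each of $\Pi$ and $\sa$ by an operator of norm at most $C\sum_{t\ge1}(2^{\gamma t}-1)2^{-t}\le C\gamma$. As $\|\Pi\|\le1$ and $\|2-\sa\|\le\frac74$, the three inequalities hold for small $\gamma$. Finally $\hat h$ is harmonic on $R$, so $\|\chi_i\sD\hat h\|\le C2^{i-j_0}\|\sD\hat h\|$.
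\end{proof}

\subsection{Proof of Proposition~\ref{prop:convex}}
We use induction on $k$. Let $R=R_Z$, and replace the maximal lower-level regions inside $R$ by their surrogates. Only the sign $\sigma=\sigma_Z$ remains. Let $H^\sigma$ be the resulting action on $\cC(R)$, and let $e^{-V^\sigma}$ be the integral of $e^{-H^\sigma}$ over the field in $R$. Up to an additive constant, $V_R=-\log(e^{-V^+}+e^{-V^-})$. So, for weights $\pi_\pm\ge0$ summing to one,
\begin{equation}\label{eq:mixture}
\partial_h^2V_R=\pi_+\partial_h^2V^++\pi_-\partial_h^2V^--\pi_+\pi_-\big(\partial_hV^+-\partial_hV^-\big)^2.
\end{equation}
By Claim~\ref{claim:U} and the induction hypothesis in the form~\eqref{eq:surrogate}, the Hessian of $H^\sigma$ is $\sD^*\sa\sD$, where $\kappa_k\le\sa\le3$ has range at most $\ell_k^2\le N_k$. In particular $H^\sigma(\bA)-\frac12\kappa_k\cE_R(\hat\bA)$ is convex. Marginals of log-concave functions are log-concave (Pr\'ekopa's theorem, see~\cite{BL}), so $\partial_h^2V^\sigma\ge\kappa_k\cE_R(\hat h)$. Translating the integration variables along $\hat h$ gives
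\begin{equation}\label{eq:derivs}
\partial_hV^\sigma=\bE^\sigma\partial_{\hat h}H^\sigma,\qquad\partial_h^2V^\sigma\le\bE^\sigma\partial_{\hat h}^2H^\sigma\le3\,\cE_R(\hat h),
\end{equation}
where $\bE^\sigma$ is the Gibbs expectation for $H^\sigma$ with the given boundary field. By~\eqref{eq:mixture}, it remains to prove
\begin{equation}\label{eq:goal}
|\partial_hV^+-\partial_hV^-|\le\ell_k^{-1}\|\sD\hat h\|\,.
\end{equation}

We first remove the vortices of $Z$ by a change of variables. Let $\mathbf m^\sigma$ be a pair of minimal fillings of $q\one_Z$ and $q'\one_Z$ for the sign $\sigma$. By minimality, each $1$-component of the support of a filling contains an edge of a plaquette in $Z$. So $\mathbf m^\sigma$ is supported within distance $N_k$ of $Z$, and in particular in $R$. From now on $H^\sigma$ stands for $H^\sigma(\cdot+2\pi\mathbf m^\sigma)$. This changes neither $V^\sigma$ nor the bounds on the Hessian.

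Let $Y$ be the set of cells within distance $3N_k$ of $Z$, so that $|Y|\le CN_k^{d+1}$. We claim that there is $\mathsf f=\mathsf f(\bA)$ with
\begin{equation}\label{eq:source}
\partial_uH^+-\partial_uH^-=\langle\mathsf f,\sD u\rangle,\qquad\supp\mathsf f\subset Y,\qquad\|\mathsf f\|\le C\sqrt\alpha\,N_k\,.
\end{equation}
To see this, compare each $H^\sigma$ with the unshifted action in which all labels on $Z$ are $\sI_0$. By~\eqref{eq:shift}, the plaquette terms are identical, and an edge $e$ in $Z\cup\supp\mathbf m^\sigma$ contributes at most $C\sqrt\alpha(1+|\mathbf m_e^\sigma|)$ to $\mathsf f$. A surrogate $\widetilde V_{R'}$ contributes a vector on $\cC(R')$ of norm at most $6\pi\|\sD\mathbf m^\sigma\|_{\cC(R')}$. This equals $6\pi\sqrt\alpha\|\mathbf m^\sigma\|_{R'}$, because $\sd\mathbf m^\sigma$ is supported in $Z$, which is disjoint from $\cC(R')$. This proves~\eqref{eq:source}. The point is that $\beta$ does not appear in it.

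Fix the boundary field, and give the fields in $R$ the inner product $\langle\sD\cdot,\sD\cdot\rangle$. Run the Langevin dynamics $\bA_t^\pm$ for $H^\pm$ in this inner product, with the same initial state and noise. For an average $\sa_t$ of values of $\sa$, and with $\mathsf f_t=\mathsf f(\bA^+_t)$, the vector $\zeta_t=\sD(\bA_t^+-\bA_t^-)$ solves
\[
\dot\zeta=-\Pi(\sa_t\zeta+\mathsf f_t)=-2\zeta+\Pi(2-\sa_t)\zeta-\Pi\mathsf f_t,\qquad\zeta_0=0\,.
\]
Along a fixed trajectory this equation is linear. So $\zeta=\sum_{y\in Y}\zeta^y$, where $\zeta^y$ solves it with the source $\mathsf f_t^y=\mathsf f_t\one_{\{y\}}$.

Apply Lemma~\ref{lem:weight} at $y$, with $s=N_k$ and the largest $j_0$ such that $2^{j_0}s\le\ell_{k+1}/20$. Gronwall's inequality gives
\[
\|w_y\zeta_t^y\|\le16\,w_y(y)\sup\|\mathsf f\|\le C(N_k/\ell_{k+1})^\gamma\sqrt\alpha\,N_k\,.
\]
Consequently
\begin{align*}
\big|\partial_{\hat h}H^+(\bA_t^+)-\partial_{\hat h}H^-(\bA_t^-)\big|
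&\le\sum_{y\in Y}\|w_y(\sa_t\zeta_t^y+\mathsf f_t^y)\|\,\|w_y^{-1}\sD\hat h\|\\
&\le C\sqrt\alpha\,N_k^{d+2}(N_k/\ell_{k+1})^\gamma\,\|\sD\hat h\|\le\ell_k^{-1}\|\sD\hat h\|\,,
\end{align*}
by the choice of $a$. The functions $\partial_{\hat h}H^\pm$ are Lipschitz, and the dynamics converge to equilibrium in Wasserstein distance. Taking expectations and letting $t\to\infty$, we get~\eqref{eq:goal} from~\eqref{eq:derivs}.\qed

\section{Wild cells are rare}\label{sec:wild}
In this section we prove Proposition~\ref{prop:wild}, apart from one step in $d=2$.

\subsection{Filling the vortices}
\begin{claim}\label{claim:fill}
Let $t\ge1$, and let the support of $v\in\bZ^P$ have diameter at most $t$. If $d\ge3$, assume $\sd v=0$. If $d=2$, assume that $\sum_pv_p=0$ or that the support is within distance $t$ of the boundary of $\La$. Then $\Fill(v)\le Ct^d\|v\|_1$.
\end{claim}
\begin{proof}
This is the discrete Poincar\'e lemma. Call a face of a cube $Q\subset\La$ \emph{inner} if it is not on the boundary of $\La$. Choose $Q$ of side at most $Ct$ that contains the support away from its inner faces. In the last case of the claim, let $Q$ meet the boundary of $\La$.

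The forms on $Q$ that vanish on inner faces, extended by zero, are a subcomplex of the forms on $\La$. It is the tensor product of $d$ such complexes on intervals. On the $i$th interval, summation from an endpoint (an inner one, if possible) gives an operator $h_i$ with entries in $\{0,\pm1\}$ such that $\sd h_i+h_i\sd=1-\pi_i$. If there is one inner endpoint, $\pi_i=0$. If there are none, $\pi_i$ acts only on $0$-forms, replacing a function by its value at an endpoint. If there are two, $\pi_i$ acts only on $1$-forms, moving their total sum to the last edge.

With the usual signs, $h=\sum_i\pm\pi_1\otimes\dots\otimes\pi_{i-1}\otimes h_i\otimes1\otimes\dots\otimes1$ has bounded integer entries and satisfies $\sd h+h\sd=1-\bigotimes_i\pi_i$. Since $Q$ and $\La$ are cubes, either $Q=\La$ or every interval has an inner endpoint. Hence $\bigotimes_i\pi_i$ annihilates $v$ in all cases, and $hv$ is a filling of $v$.
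\end{proof}

Given $\rho:\cC\to\{0\}\cup[1,\infty]$, join two cells $x,y$ with $\rho_x,\rho_y>0$ if $\dist(x,y)\le\min\{\rho_x,\rho_y\}$. Call the resulting components \emph{molecules}. The next lemma concerns one replica.

\begin{lemma}\label{lem:radii}
Let $K\ge1$ and $\la\ge\alpha$. On an extension of the probability space there is a random function $\rho$, positive on all defects, such that:
\begin{enumerate}
\item[\rm(i)] $\{\rho>0\}$ is $\alpha$-sparse, and $\{\rho>r\}$ is $(r,r^{-K})$-rare for $\alpha\le r\le\la$;
\item[\rm(ii)] a molecule $Y$ with $r=\max_Y\rho<\infty$ has no singular plaquette, and $\Fill(q\one_Y)\le C(r|Y|)^{d+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}[Proof for $d\ge3$]
Let $\rho_x=\infty$ within distance $1$ of $\cS$. Let $\rho_x=\max\{1,|q_x|\}$ on the other defects, and $\rho_x=0$ elsewhere. Then (i) follows from Lemma~\ref{lem:sparse}. For (ii), consider a three-dimensional unit cube with a face in $Y$. None of its faces is in $\cS$. By~\eqref{eq:offS} and $\sd\sd A=0$ we have $2\pi|\sd q|\le\frac64$ on this cube, so $\sd q=0$ there. All its faces with $q_p\ne0$ belong to $Y$. Thus $\sd(q\one_Y)=0$, and Claim~\ref{claim:fill} applies with $t=r|Y|$.
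\end{proof}
The case $d=2$ is proved in Section~\ref{sec:plane}.

\subsection{Proof of Proposition~\ref{prop:wild}}
If $k_*=0$, use Lemma~\ref{lem:sparse} and~\eqref{eq:top}. Otherwise $\la\ge\alpha$. Let $K_1=\max\{(4a+1)K,2ad+2\}$. Apply Lemma~\ref{lem:radii} to both replicas with the exponent $8aK_1$, and put $\bar\rho=\max\{\rho,\rho'\}$.

Define a second hierarchy, starting from $\widetilde\cB_0=\{\bar\rho>0\}$. For $k<k_*$, let $\widetilde\cB_{k+1}$ be the union of those $\ell_{k+1}$-components of $\widetilde\cB_k$ that contain a \emph{witness}. A witness is either a cell with $\bar\rho>\ell_k$, or a set of $6a$ cells of $\widetilde\cB_k$ with pairwise distances greater than $\ell_k^2$. By~\eqref{eq:top}, it suffices to prove the following two statements for $k\le k_*$. Both hold for $k=0$, and we use induction.

\smallskip
\emph{The set $\widetilde\cB_k$ is $(\ell_k^2,\ell_k^{-K_1})$-rare.}
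If $x\in\widetilde\cB_{k+1}$, then $B(x,20a\ell_{k+1})$ contains a witness. Indeed, either the component of $x$ stays in this ball, or a chain leaving the ball supplies $6a$ separated cells. By Claim~\ref{claim:rules}, the sets of $x$ that have a witness of the two kinds are rare with separation $\ell_{k+1}^2$ and parameters
\[
C\ell_{k+1}^d\ell_k^{-4aK_1}\qquad\text{and}\qquad\big(C\ell_{k+1}^d\ell_k^{-K_1}\big)^{6a}.
\]
Both are at most $\ell_{k+1}^{-3K_1}$, so the union has parameter $2\ell_{k+1}^{-3K_1/2}\le\ell_{k+1}^{-K_1}$.

\smallskip
\emph{We have $\cB_k\subset\widetilde\cB_k$.}
Let $X$ be an $\ell_{k+1}$-component of $\widetilde\cB_k$ with no witness. Then $X\cap\cB_k$ is a union of $\ell_{k+1}$-components of $\cB_k$, and we must show that they are tame. On $X$ we have $\bar\rho\le\ell_k$, and $|X|\le6a(5\ell_k^2)^d\le\ell_k^{2d+1}$.

A cell discarded at a step $j<k$ has $\bar\rho\le\ell_j$ and is farther than $\ell_{j+1}$ from $X$. A cell of $\widetilde\cB_k\setminus X$ is farther than $\ell_{k+1}$ from $X$. So $X$ contains every molecule, of either replica, that it meets. In particular it has no singular plaquette. Next, for each $j<k$, the set $X$ is a union of $\ell_{j+1}$-components of $\widetilde\cB_j\supset\cB_j$. So it also contains every tame cluster of level $j$ that it meets. Subtracting these clusters from the molecules, we get
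\[
\Fill(q\one_{X\cap\cB_k})\le C(\ell_k|X|)^{d+1}+\ell_k|X|\le N_k\,,
\]
where we used $N_j\le\ell_k$ for $j<k$.

Split a minimal filling according to the $1$-components of its support. The exterior derivatives of the pieces have disjoint supports, each of diameter at most $N_k<\ell_{k+1}$. Each support therefore lies in a single $\ell_{k+1}$-component $Z$ of $X\cap\cB_k$. Hence $\Fill(q\one_Z)\le N_k$ for each such $Z$. The same holds for $q'$, so $Z$ is tame.\qed

\section{Dealing with vortices in the plane}\label{sec:plane}
It remains to prove Lemma~\ref{lem:radii} for $d=2$, where a single vortex has no local filling.

\subsection{A mixture of Villain models}
In this subsection $d\ge2$ is arbitrary and $\beta\ge\alpha$. Let
\[
p_T(t)=(2\pi T)^{-1/2}\sum_{j\in\bZ}e^{-(t+2\pi j)^2/2T}=\frac1{2\pi}\sum_{j\in\bZ}e^{-Tj^2/2}e^{ijt}.
\]
Hartman and Watson~\cite{HW} proved that for each $J>0$ there is a probability measure $\nu_J$ on $(0,\infty)$ with $e^{J\cos t}=2\pi z(J)\int p_T(t)\,\nu_J({\rm d}T)$, where $z(J)$ is the mean of the left side.

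Inserting this at every cell couples $\theta$ with variances $T_x$ and real numbers $X_x\equiv\theta_x\pmod{2\pi}$. Here $X_p$ is a separate variable, not the exterior derivative of $X_E=(X_e)_{e\in E}$. Let $v=(\sd X_E-X_P)/2\pi\in\bZ^P$. Given $T$, the density of $(X_E,v)$ on $\bR^E\times\bZ^P$ is proportional to $\exp(-\sum_xX_x^2/2T_x)$. So the conditional law of $v$ is proportional to $e^{-\cG(v)}$, where $\cG$ is the positive definite quadratic form
\begin{equation}\label{eq:G}
\cG(v)=\min\Big\{\sum_x\frac{Y_x^2}{2T_x}\,:\,Y\in\bR^\cC,\ \sd Y_E-Y_P=2\pi v\Big\}.
\end{equation}
Call a cell \emph{weak} if $T_x>10/J_x$.

\begin{claim}\label{claim:villain}
For $f\in\bR^\cC$ we have $\bE[e^{\langle f,X\rangle}\mid T]\le\exp(\frac12\sum_xT_xf_x^2)$. The edges that are weak or have $|X_e|>1$ form an $\alpha$-sparse set. The corresponding set of plaquettes is $\beta$-sparse.
\end{claim}
\begin{proof}
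Let $\cZ(T,y)=\int\prod_xp_{T_x}(\theta_x-y_x)\,{\rm d}\theta$. Expanding in Fourier series shows that $\cZ(T,y)\le\cZ(T,0)$, and that $\cZ(T,0)$ is non-increasing in each $T_x$. The first fact gives the exponential moment bound, after completing the square. The second shows that, given the other variances, a cell with coupling $J$ is weak with probability at most $\nu_J(T>10/J)$. The minimum $p_T(\pi)$ of the heat kernel increases with $T$, so
\[
\nu_J(T>10/J)\le\frac{e^{-J}}{2\pi z(J)\,p_{10/J}(\pi)}\le Ce^{-2J+\pi^2J/20}\le e^{-J}.
\]
If no cell of $S$ is weak, the moment bound gives $\bP(|X_x|>1\ \forall x\in S\mid T)\le\prod_{x\in S}2e^{-J_x/20}$.
\end{proof}

\subsection{Testing for neutrality}
Now let $d=2$ and $\la\ge\alpha$. For $Z\subset P$ write $v(Z)=\sum_{p\in Z}v_p$. A \emph{test} of $Z$ with strength $M$ fails if $v(Z)\neq0$. If $v(Z)=0$, it fails with probability $3e^{-M}$, using fresh randomness, and passes otherwise. The artificial failures keep the conditional law of $v$ positive definite.

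Let $c_0>0$ be a small absolute constant. In a preliminary round, test with strength $c_0\alpha$ each single plaquette that is not weak and has no weak edge. Let $\mathcal V_0$ be the set of plaquettes that were not tested or failed.

Let $r_0=\alpha$ and $r_{k+1}=r_k^{3/2}$, and let $\bar k$ be the first $k$ with $r_k^3>\la$. In round $k$, for $0\le k<\bar k$, an \emph{island} is a non-empty set $Z\subset\mathcal V_k$ of diameter at most $r_k$ whose distance from $\mathcal V_k\setminus Z$ exceeds $r_{k+1}/4$.
\begin{itemize}
\item An island within distance $r_{k+1}/4$ of the boundary of $\La$ is removed without a test. We call it a \emph{boundary island}.
\item Any other island with no weak plaquette within distance $r_{k+1}/4$ is tested with strength $c_0\alpha\log r_k$, and is removed if it passes.
\end{itemize}
The plaquettes that remain form $\mathcal V_{k+1}$. We write $M_Z$ for the strength of a test of $Z$.

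\begin{claim}\label{claim:energy}
Fix $T$ and the outcomes before some round. Let $\mathcal F$ consist of the tests that have failed and the tests of the current round. Let $\cL$ be the group of $v\in\bZ^P$ with $v(Z)=0$ for all tests $Z$ that have passed. Then
\[
\sum_{Z\in\mathcal F}M_Z\,v(Z)^2\le\tfrac12\cG(v)\qquad\text{for all }v\in\cL.
\]
\end{claim}
\begin{proof}
Choose a center in each island. For an island $Z$ of round $j$, let $\widehat Z$ be the square of radius $3r_j$ about its center. Let $\varrho_k(x,y)$ be the least $\ell^\infty$ length of a path in $\bR^2$ from $x$ to $y$, when travel is free inside the squares of islands removed before round $k$. We first show that
\begin{equation}\label{eq:chemical}
\varrho_k(x,y)\ge\vartheta_k|x-y|-r_k,\qquad\text{where }\ \vartheta_k=1-35\sum_{j<k}\frac{r_j}{r_{j+1}}\ge\frac12\,.
\end{equation}
The squares of round $k$ have diameter $6r_k$ and are at least $r_{k+1}/5$ apart. A path for $\varrho_{k+1}$ may be assumed to use each of them at most once. If it uses $t$ of them, its other $t+1$ pieces have total displacement $\Sigma\ge|x-y|-6r_kt$, and $t\le1+5\Sigma/r_{k+1}$. By induction its length is at least $\vartheta_k\Sigma-(t+1)r_k\ge\vartheta_{k+1}|x-y|-8r_k$. This proves~\eqref{eq:chemical}.

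For a preliminary test let $h_Z=\one_Z$. For an island $Z$ tested in round $k$, with center $z$, let $h_Z(p)=\varphi(\varrho_k(z,p))$. Here $\varphi=1$ on $[0,3r_k]$, $\varphi=0$ on $[r_{k+1}/40,\infty)$, and $\varphi(t)$ is affine in $\log t$ in between. By~\eqref{eq:chemical}, both $h_Z$ and $\sd^*h_Z$ are supported in $B(z,r_{k+1}/10)$, and $|(\sd^*h_Z)_e|\le C/(\dist(e,z)\log r_k)$. Thus
\begin{equation}\label{eq:hZ}
\|\sd^*h_Z\|^2\le C/\log r_k,\qquad\|h_Z\|^2\le r_{k+1}^2\,.
\end{equation}
The function $h_Z$ equals $1$ on $\widehat Z$ and is constant on the square of each previously removed island. It vanishes on earlier boundary islands and on $\mathcal V_k\setminus Z$. Hence $\langle h_Z,v\rangle=v(Z)$ on $\cL$. It also vanishes on weak plaquettes. The two plaquettes beside an interior weak edge lie in $\mathcal V_0$ and are never separated by an island, so $\sd^*h_Z$ vanishes on weak edges.

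The supports of $\sd^*h_Z$ for the islands in $\mathcal F$ are pairwise disjoint. This is clear within a round. Suppose $Z$ is tested in round $k$ and $Z'$ failed in round $j<k$. The center $z'$ of $Z'$ lies in an island removed in a round strictly between $j$ and $k$, or in $Z$, or in $\mathcal V_k\setminus Z$. In each case $h_Z$ is constant on $B(z',r_{j+1})$.

Let $Y$ be the minimizer in~\eqref{eq:G}. Then $2\pi v(Z)=\langle\sd^*h_Z,Y_E\rangle-\langle h_Z,Y_P\rangle$, so
\[
M_Z\,v(Z)^2\le M_Z\|\sd^*h_Z\|^2\sum_{e\in\supp\sd^*h_Z}Y_e^2+M_Z\|h_Z\|^2\sum_{p\in\supp h_Z}Y_p^2\,.
\]
Sum over $\mathcal F$ and use~\eqref{eq:hZ}. An edge occurs at most three times, with total coefficient at most $Cc_0\alpha$. A plaquette occurs at most once per round, with total coefficient at most $c_0\alpha(1+\sum_{k<\bar k}r_{k+1}^2\log r_k)\le c_0\alpha\la^2=c_0\beta$. No weak cell occurs. So the sum is at most $Cc_0\cG(v)$, and we choose $c_0$ accordingly.
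\end{proof}

\begin{claim}\label{claim:fail}
Given $T$ and the earlier outcomes, any $j$ given tests in a round of strength $M$ all fail with probability at most $(6e^{-M})^j$.
\end{claim}
\begin{proof}
Define $f_M$ on $\bZ$ by $f_M(0)=3e^{-M}$ and $f_M(t)=e^{-Mt^2}$ for $t\ne0$. Since $f_M(0)\ge\sum_{t\ne0}f_M(t)$, this function is positive definite and has sum at most $6e^{-M}$. Given $v$, a test of $Z$ fails with probability $e^{Mv(Z)^2}f_M(v(Z))$.

Let $Z_1,\dots,Z_j$ be the given tests. The conditional law of $v$ is supported on $\cL$ and is proportional to $W(v)\prod_ie^{-Mv(Z_i)^2}$, where
\[
W(v)=\exp\Big(-\cG(v)+\sum_iMv(Z_i)^2+\sum_{Z\text{ failed}}M_Zv(Z)^2\Big)\prod_{Z\text{ failed}}f_{M_Z}(v(Z))\,.
\]
By Claim~\ref{claim:energy} the first factor is a Gaussian function on $\cL$. So $W$ is summable and positive definite on $\cL$. Its sum over a coset of a subgroup is then at most its sum over the subgroup. Let $W_0$ be its sum over $\{v\in\cL:v(Z_1)=\dots=v(Z_j)=0\}$. The probability in question equals
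\[
\frac{\sum_vW(v)\prod_if_M(v(Z_i))}{\sum_vW(v)\prod_ie^{-Mv(Z_i)^2}}\le\frac{W_0\,(6e^{-M})^j}{W_0}\,.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:radii} in the plane}
By Claims~\ref{claim:villain} and~\ref{claim:fail}, the set $\mathcal V_0$ is $\alpha$-sparse. Let $K_2=20K$. We show by induction that $\mathcal V_k$ is $(r_k,r_k^{-K_2})$-rare for $k\le\bar k$.

Let $p\in\mathcal V_{k+1}$. If $\mathcal V_k\cap B(p,r_{k+1}/3)$ has diameter at most $r_k$, it is an island. So one of three things happens: this ball contains two plaquettes of $\mathcal V_k$ at distance greater than $r_k$, or it contains a weak plaquette, or $p$ lies in an island that failed in round $k$. By Claims~\ref{claim:rules}(b), \ref{claim:villain} and~\ref{claim:fail}, the three sets of such $p$ are rare with separation $r_{k+1}$ and parameters
\[
Cr_{k+1}^{4-4K_2/3},\qquad Cr_{k+1}^2e^{-c\beta},\qquad6r_k^{-c_0\alpha}.
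\]
Claim~\ref{claim:rules}(a) with the weights $\frac9{10},\frac1{20},\frac1{20}$ completes the induction.

Let $m=(A-X_E)/2\pi\in\bZ^E$, and let $\mathcal M$ be the set of plaquettes with an edge in $\supp m$. Let $\cS_1=\cS\cup\{p:|X_p|>1\}$. By Lemma~\ref{lem:sparse} and Claim~\ref{claim:villain}, $\mathcal M$ is $\alpha$-sparse and $\cS_1$ is $\beta$-sparse. Off $\cS_1$ we have $X_p=A_p-2\pi q_p$ by~\eqref{eq:offS}, and therefore
\begin{equation}\label{eq:qv}
q_p=v_p+\sd m_p\,.
\end{equation}
Let $\rho=\infty$ on $\cS_1\cup\mathcal V_{\bar k}$. On the other plaquettes removed in round $k$, let $\rho_p=\max\{|q_p|,r_{k+1}\}$. On the remaining defects and the rest of $\mathcal M$, let $\rho_x=\max\{1,|q_x|\}$. Elsewhere let $\rho=0$.

The set $\{\rho>0\}$ is $\alpha$-sparse. Given $\alpha\le r\le\la$, let $k$ be the largest index up to $\bar k$ with $r_k\le r$. Then $r_k\ge r^{1/3}$ and $\{\rho>r\}\subset\cS_1\cup\{|q|>r\}\cup\mathcal V_k$. This gives (i).

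Let $Y$ be a molecule with $r=\max_Y\rho<\infty$. It avoids $\cS_1\cup\mathcal V_{\bar k}$ and contains every removed island that it meets. It contains both or neither of the plaquettes beside an interior edge of $\supp m$. Also $v=0$ off $\mathcal V_0$. By~\eqref{eq:qv}, the sum of $q$ over $Y$ is zero unless $Y$ contains a boundary island or a plaquette at the boundary. In those cases $Y$ comes within distance $r$ of the boundary. Claim~\ref{claim:fill} with $t=2r|Y|$ gives (ii).\qed

\section{The upper bound on the mass}
We now prove Theorem~\ref{thm:mass}. The local marginals of $\mu_\La$ have densities bounded uniformly in $n$, so Theorem~\ref{thm:main} passes to $\mu$. This gives the lower bound.

Let $\beta\ge\alpha$. Fix a smooth, odd, $2\pi$-periodic function $\phi$ with $\phi(t)=t$ on $[-1,1]$. Let $p(z)$ be the plaquette at $z\in\bZ^d$ spanned by the first two unit vectors $\mathbf e_1,\mathbf e_2$, and let $\phi_z=\phi(\theta_{p(z)})$. It has mean zero. Put
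\[
\Gamma(k)=\sum_{z\in\bZ^d}\bE_\mu[\phi_0\phi_z]\cos(kz_1)\,.
\]

\begin{lemma}\label{lem:three}
We have $\Gamma(\pi)\le C/\beta$, $\ \Gamma(1/\la)\ge c/\beta$ and $|\Gamma(0)|\le C/\beta^2$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:main}, $\sum_z|z|\,|\bE_\mu\phi_0\phi_z|\le\beta^C$. Let $Q$ be the cube of radius $\lceil\beta^{C_1}\rceil$ about the origin, and let $\Phi_k=\sum_{z\in Q}e^{ikz_1}\phi_z$. If $C_1=C_1(d)\ge1$ is large, then
\[
\Gamma(k)=|Q|^{-1}\bE_\mu|\Phi_k|^2+O(\beta^{-2}),\qquad\Gamma(0)=\bE_\mu[\phi_0\Phi_0]+O(\beta^{-2}).
\]
We estimate these expectations under $\mu_{\La_n}$, uniformly for large $n$.

With probability at least $1-|Q|e^{-c\beta}$, no $p(z)$ with $z\in Q$ is weak and $\phi_z=X_{p(z)}$ throughout $Q$. The moment bound of Claim~\ref{claim:villain} then gives $\bE|\Phi_\pi|^2\le10|Q|/\beta+C|Q|^3e^{-c\beta}$. This proves the first inequality.

For the second we use Mermin's argument~\cite{Mermin}. Let $k=1/\la$. Let $u=e^{-ikz_1}$ on the edges $(z,z+\mathbf e_2)$ with $z\in Q\cup(Q+\mathbf e_1)$, and $u=0$ on other edges. With $H=-\sum_xJ_x\cos\theta_x$, integration by parts gives
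\[
\bE[\Phi_k\partial_uH]=\bE\partial_u\Phi_k=(e^{-ik}-1)\sum_{z\in Q}\bE\phi'(\theta_{p(z)}),\qquad\bE|\partial_uH|^2\le\sum_xJ_x|u_x|^2\le C\alpha|Q|\,.
\]
By Lemma~\ref{lem:sparse}, $\bE\phi'(\theta_p)\ge\frac12$. Cauchy--Schwarz yields $\bE|\Phi_k|^2\ge ck^2|Q|/\alpha=c|Q|/\beta$.

For the third, take two replicas and let $F_1=\phi_0(\theta)-\phi_0(\theta')$ and $F=\Phi_0(\theta)-\Phi_0(\theta')$. Outside an event of probability $C|Q|\beta^{-K}$, no $p(z)$ with $z\in Q$ is wild or lies in the set $\cS$ of either replica. In that case $\phi_z=\sd(A-2\pi m)_{p(z)}$, where $m$ is the sum over tame clusters $Z$ of minimal fillings of $q\one_Z$, chosen by a fixed rule. So $\Phi_0$ telescopes to a sum of terms $\pm(A-2\pi m)_e$ over edges along two faces of $Q$. Given $\cQ$, each term is a function of the spin containing $e$. The same holds in the second replica. Let $F_2$ be the difference of the two boundary sums, truncated at $\pm\|F\|_\infty$. Since $\bE[F_1\mid\cQ]=0$, Lemma~\ref{lem:decay} gives
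\[
2|\bE\phi_0\Phi_0|=|\bE F_1F|\le|\bE F_1F_2|+C|Q|^2\beta^{-K}\le\beta^C|Q|e^{-c\beta/\la}+C|Q|^2\beta^{-K}.
\]
This is at most $\beta^{-2}$ for a suitable $K=K(d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mass}]
Let $G(t)=\sum_{z:z_1=t}\bE_\mu[\phi_0\phi_z]$. Given the edges in the hyperplane $z_1=0$, the two halves of $\La_n$ are independent and their laws are mirror images. So $\mu$ is reflection positive. The reflection sends $\phi_z$ to $-\phi_{\bar z}$, where $\bar z=(-1-z_1,z_2,\dots,z_d)$. Averaging over the other coordinates, we see that the matrix $(-G(t+t'+1))_{t,t'\ge0}$ is positive semidefinite. By Hamburger's moment theorem there is a finite positive measure $\nu$ with $-G(t+1)=\int s^t\,\nu({\rm d}s)$ for all $t\ge0$. By the definition of $\mathfrak m$, it is supported in $[-e^{-\mathfrak m},e^{-\mathfrak m}]$. Summing geometric series,
\[
\Gamma(k)-\Gamma(0)=2\int\frac{(1+s)(1-\cos k)}{(1-s)(1-2s\cos k+s^2)}\,\nu({\rm d}s)\,.
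\]
The ratio of the integrand to its value at $k=\pi$ is
\[
\frac{(1+s)^2(1-\cos k)}{2(1-2s\cos k+s^2)}\le\frac{k^2}{(1-e^{-\mathfrak m})^2}\,.
\]
Taking $k=1/\la$ and using Lemma~\ref{lem:three}, we get $1-e^{-\mathfrak m}\le C/\la$. When $\beta/\alpha$ is large, this gives $\mathfrak m\le C\sqrt{\alpha/\beta}$.
\end{proof}

\end{document}
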